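\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\Fp}{\overline{\mathbb F}_p}

\begin{document}

\title[Products of conjugacy classes attaining Ree's bound]{Products of conjugacy classes attaining Ree's bound: the Hurwitz problem with many branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $k$ permutations have product $1$ and generate a transitive subgroup of $S_d$, then by Ree's theorem their indices add up to at least $2d-2$. Deciding which lists of conjugacy classes attain this bound is the Hurwitz existence problem for rational functions. Bara\'nski settled it for $k\geq d$. We settle it for $k\geq K\sqrt d$, where $K$ is an absolute constant, with no restriction on the degree or on the cycle types. In this range every obstruction comes from a cyclic, dihedral, tetrahedral, octahedral or icosahedral group, and we give a necessary and sufficient condition in terms of these groups. The proof groups the cycles into clusters whose total lengths are divisible by a prime $p$ near $\sqrt d$, and lifts a $p$-th power from characteristic $p$.
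\end{abstract}

\maketitle

\section{Introduction}

Products of conjugacy classes of the symmetric group are best understood for classes of cycles. Following Bertram \cite{be} and Herzog, Kaplan and Lev \cite{hkl}, Kishnani, Kundu and Mishra \cite{kkm} completed the determination of the largest alternating group covered by a given power of the class of $l$-cycles. Their upper bounds come from applying a theorem of Ree \cite{re} to the orbits of a factorization. For a partition $\lambda$ of $d$ with $\ell(\lambda)$ parts, let $v(\lambda)=d-\ell(\lambda)$ be its index. Ree's theorem says that if permutations of cycle types $\lambda_1,\dots,\lambda_k$ have product $1$ and generate a transitive group, then $\sum v(\lambda_i)\geq 2d-2$. To describe products of arbitrary classes one needs a converse. This article concerns the extremal case, in which equality holds.

A \emph{datum} of degree $d$ is a list of $k$ non-trivial partitions of $d$ with $\sum v(\lambda_i)=2d-2$. It is \emph{realizable} if permutations as above exist. By Riemann's existence theorem, this happens exactly when the $\lambda_i$ are the ramification profiles of a rational function of degree $d$ over its branch points, whose positions may be prescribed. The question of which data are realizable goes back to Hurwitz; see \cite{pe} for a survey.

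Non-realizable data exist in every composite degree \cite{eks}. Song, Wen and Zhang \cite{swz} recently proved that there are none in prime degree. The answer is also known when some partition has one part \cite{th} or two parts \cite{pa1}, and when all but two of the classes consist of cycles \cite{bo,sx}. Bara\'nski \cite{ba} proved that every datum with $k\geq d$ is realizable, and Wei \cite{we} extended this to $k>1+\min\ell(\lambda_i)$. Zheng \cite{zh} conjectured that $k>1+d/q$ suffices for composite $d\neq4$, where $q$ is the least prime factor of $d$. Below that bound there are non-realizable data, so a solution there has to classify them. We do this for $k\geq K\sqrt d$.

A \emph{type} is one of the triples $a=(a_1,a_2,a_3)$ equal to $(2,2,m)$ with $m\geq2$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. The last three are called \emph{polyhedral}. Let
\[
\Gamma_a=\langle A_1,A_2,A_3\mid A_1^{a_1}=A_2^{a_2}=A_3^{a_3}=A_1A_2A_3\rangle\subset SL_2(\mathbb C)
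\]
be the corresponding finite group. The common value of the four words is $-1$. To three partitions $\lambda_1,\lambda_2,\lambda_3$ of $d$ we attach the equation
\begin{equation}\label{eq}
\prod_{i=1}^3\ \prod_{x\in\lambda_i}X_{i,x}=(-1)^d,\qquad X_{i,x}\text{ conjugate in }\Gamma_a\text{ to }A_i^x,
\end{equation}
with one unknown for each part. A solution is \emph{non-abelian} if the $X_{i,x}$ do not all commute. Whether one exists does not depend on the order of the factors.

\begin{definition}
A list of partitions of $d$ is \textbf{obstructed} if its members can be numbered so that one of the following holds.
\begin{enumerate}[label=\textup{(O\arabic*)}]
\item The parts of $\lambda_1\cup\lambda_2$ have a common divisor greater than $1$.
\item $\lambda_1\cup\lambda_2$ has exactly two odd parts, and $\gcd(\lambda_3)>1$.
\item For some polyhedral type, \eqref{eq} has no non-abelian solution.
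\end{enumerate}
\end{definition}

\begin{main}\label{A}
There is an absolute constant $K$ such that every unobstructed datum of degree $d$ with at least $K\sqrt d$ members is realizable.
\end{main}

Obstructed data reduce to smaller degree. By a \emph{Klein map} we mean the natural map $\phi\colon\PP/H\to\PP/G$, where $H\subsetneq G$ are finite subgroups of $PGL_2(\mathbb C)$. These maps are classical and have at most three branch points; powers and Chebyshev polynomials are examples. A datum $D'$ is a \emph{quotient} of a datum $D$ if, for some Klein map $\phi$, the members of each datum can be placed at distinct points of $\PP$, with trivial partitions elsewhere, so that
\[
\lambda_z=\bigcup_{\phi(y)=z}e_\phi(y)\cdot\lambda'_y\qquad\text{for all }z\in\PP .
\]
Here $e_\phi(y)$ is the local degree of $\phi$ at $y$. This is a purely numerical condition on $D$ and $D'$.

\begin{main}\label{B}
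A datum $D$ of degree $d$ with at least $K\sqrt d$ members is realizable if and only if there is a sequence of data $D=D_0,\dots,D_t$, with $t\geq0$, in which each term is a quotient of the preceding one and $D_t$ is unobstructed.
\end{main}

\begin{maincor}\label{C}
A datum with at least $K\sqrt d$ members, each of which has greatest common divisor $1$, is realizable. Zheng's conjecture holds for rational functions of degree $d$ whenever the least prime factor of $d$ is at most $\sqrt d/K$.
\end{maincor}

The first assertion is the case of Zieve's conjecture (see \cite{pe}) that falls in our range. Sections \ref{regular}--\ref{alldegrees} treat three arbitrary partitions accompanied by transpositions. Section \ref{final} deduces the results above.

\begin{remark}
Condition \textup{(O3)} matters even when $k$ is proportional to $d$. Let $d=84+30r$ and take the datum formed by $[2^{d/2}]$, $[3^{d/3}]$, $[6^4,5^{12+6r}]$ and $r$ classes of transpositions. For the type $(2,3,5)$, equation \eqref{eq} asks for four conjugates of $A_3$ with product $(-1)^r$. In the unit sphere $SU(2)$ each of them is at distance $\pi/5$ from $1$. For odd $r$ there is therefore no solution, and the datum is not realizable by Lemma \ref{necessary}.
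\end{remark}

\begin{remark}
Some lower bound on $k$ is needed in Theorem \ref{A}: the datum $([2^{10},1],[4^5,1],[4^5,1])$ is unobstructed, but it is not realizable \cite{pp}. We do not decide whether $K\sqrt d$ can be replaced by a constant. We do not compute $K$, and we do not treat covers of positive genus.
\end{remark}

Obstructions of these kinds are known. Condition (O1) underlies the examples in \cite{eks}. Forced factorization through spherical orbifolds is studied by Pakovich \cite{pa2}. Constraints from $SU(2)$ appear in the work of Mondello and Panov \cite{mp} on spherical metrics, which Zhu \cite{zhu} applied to branched covers. Our contribution is that there are no other obstructions. The idea of producing covers from inseparable maps in characteristic $p$ comes from \cite{swz}, although our lifting argument is a dimension count and does not use their results.

\subsection{Notations}
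Partitions are multisets of positive integers, and $\cup$ adds multiplicities. For a multiset $U$ we write $\Sigma U$ for its sum and $m\cdot U$ for the result of multiplying its elements by $m$. We say that $\lambda$ \emph{refines} $\mu$ if $\mu$ arises from $\lambda$ by merging parts. Once a type is fixed, a part $x\in\lambda_i$ is \emph{regular} if $x=a_i$ and \emph{fractional} if $a_i\nmid x$. Thus $A_i^x$ is non-central exactly when $x$ is fractional. We put $N=1100$ and $(z_1,z_2,z_3)=(0,1,\infty)$. All constants implied by $O(\cdot)$ are absolute and independent of the constants $K_1$, $K_2$, $K$, which are chosen sufficiently large, in that order.

\section{Known results and some general lemmas}

We begin with the polynomial case.

\begin{theorem}[\cite{th}; Proposition 5.2, \cite{eks}]\label{thom}
A datum of degree $d$ containing the partition $[d]$ is realizable.
\end{theorem}

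\begin{corollary}\label{forest}
Let $\alpha_1,\dots,\alpha_r$ be partitions of $d$ with $\sum v(\alpha_j)\leq d-1$. There are permutations of these types whose product has a type $\gamma$ with $v(\gamma)=\sum v(\alpha_j)$, and $\alpha_1$ refines $\gamma$.
\end{corollary}

\begin{proof}
Adjoin transpositions and $[d]$ to obtain a datum, and realize it. Since the index is subadditive, it is additive on the partial products of the resulting factorization of a $d$-cycle. If the later factors are written as shortest products of transpositions, then each of these transpositions joins two cycles.
\end{proof}

Suppose that we replace $\alpha_1,\dots,\alpha_r$ by such a $\gamma$ in a datum. If the new datum is realizable, then so is the old one.

A \emph{triple} of degree $d$ is a list $\Lambda=(\lambda_1,\lambda_2,\lambda_3)$ of partitions of $d$, possibly trivial. We put $\ell_i=\ell(\lambda_i)$ and define the \emph{surplus}
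\[
s=s(\Lambda)=\ell_1+\ell_2+\ell_3-d-2 .
\]
The triple is \emph{solvable} if some rational function of degree $d$ has profile $\lambda_i$ over $z_i$ for each $i$, with no condition elsewhere. Equivalently, the non-trivial $\lambda_i$ together with $s$ classes of transpositions form a realizable datum.

\begin{lemma}\label{ops}
\begin{enumerate}
\item A refinement of a solvable triple is solvable.
\item If $(\lambda_i)$ and $(\mu_i)$ are solvable, of any degrees, then so is $(\lambda_i\cup\mu_i)$. It remains solvable if, for one $i$, a part of $\lambda_i$ is merged with a part of $\mu_i$.
\item If $\ell_i\leq s+1$ for some $i$, then $\Lambda$ is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_i$ denote the permutation of type $\lambda_i$. To split a part, write $\sigma_i=\sigma_i't$ with $t$ a transposition. This gives (1). For (2), place the two factorizations on disjoint sets and multiply them entrywise. Then replace the $i$-th entry $\sigma$ by the two entries $\sigma t$ and $t$, where the transposition $t$ joins the chosen cycles. This realizes the merged triple, and (1) gives the unmerged one. For (3), merge $\lambda_i$ into $[d]$ and use Theorem \ref{thom} and (1).
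\end{proof}

We need the following case of the theorem of Song and Xu, which is due to Boccara \cite{bo} when $s=0$ and is trivial when $x=1$.

\begin{theorem}[Theorem 1.1, \cite{sx}]\label{songxu}
A triple $([x,1^{d-x}],\mu,\nu)$ with $s\geq0$ is solvable if $x\leq d/\gcd(\mu\cup\nu)$.
\end{theorem}

A subgroup of $S_e$ has order prime to every prime $p>e$. Hence Grothendieck's theorem on the prime-to-$p$ fundamental group has the following consequence.

\begin{theorem}[Expos\'e XIII, \cite{sga}]\label{groth}
If a triple of degree $e$ is solvable and $p>e$ is prime, then some rational function of degree $e$ over $\Fp$ has the same three profiles.
\end{theorem}

Next come two elementary facts about multisets of integers.

\begin{lemma}\label{sums}
Let $p$ be a prime.
\begin{enumerate}
\item Among any $m$ integers there is a non-empty collection with sum divisible by $m$.
\item The subset sums of $p-1$ integers prime to $p$ cover all residues modulo $p$.
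\item Let $Q$ contain at least $2p$ integers prime to $p$. If $p\nmid m$ and $m\nmid\gcd(Q)$, then some subset of $Q$ has sum divisible by $p$ but not by $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the pigeonhole principle, and (2) follows from the Cauchy--Davenport theorem. For (3), pick $x\in Q$ with $m\nmid x$, and disjoint sets $Q_1,Q_2$ each consisting of $p-1$ other elements prime to $p$. Suppose that (3) fails. Two subsets of $Q_1\cup\{x\}$ with equal sums modulo $p$ can be completed to sum $0$ modulo $p$ by the same subset of $Q_2$. So their sums agree modulo $m$. This defines a map $\chi\colon\mathbb Z/p\to\mathbb Z/m$. Using subsets of $Q_1$ we get $\chi(y+x)=\chi(y)+x$ for all $y$. Hence $m\mid px$, a contradiction.
\end{proof}

A \emph{core} of a partition is a set of its parts which, for every $m$, contains either all or at least $N$ of the parts not divisible by $m$.

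\begin{lemma}\label{core}
Every multiset of integers in $[1,d]$ has a subset with the same greatest common divisor and at most $1+\log_2d$ elements. Every partition of $d$ has a core with $O(\log d)$ parts.
\end{lemma}

\begin{proof}
Choose elements one at a time so that each at least halves the greatest common divisor. To obtain a core, do this $N$ times, each time among the parts not yet chosen.
\end{proof}

We now turn to equation \eqref{eq}. Fix a type, put $G=\Gamma_a/\{\pm1\}$, and let $\theta\colon\PP\to\PP/G=\PP$ be the quotient map, with local degree $a_i$ over $z_i$. We use the classical normalization in which $A_i$ lifts the monodromy of $\theta$ around $z_i$ and has eigenvalue $e^{-\pi\sqrt{-1}/a_i}$ on a line $v_i\in\theta^{-1}(z_i)$.

\begin{lemma}\label{necessary}
For a solvable triple, \eqref{eq} has a solution for every type. If a rational function $f$ realizes an obstructed datum, then $f=\phi\circ h$ for a Klein map $\phi$.
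\end{lemma}

\begin{proof}
Let $f$ have profile $\lambda_i$ over $z_i$. Send the standard generators of $\pi_1(\PP\setminus\{z_1,z_2,z_3\})$ to $-A_1,A_2,A_3$. This defines a homomorphism, which we compose with $f_*$. The fundamental group of the complement of the three fibres is generated by loops around the punctures, with product $1$. After changing the sign of the image of the loop at each odd part of $\lambda_1$, we obtain a solution of \eqref{eq}. If it is abelian, then it generates a proper subgroup $H$ of $G$, and $f$ lifts through $\PP/H\to\PP/G$.

This happens under (O3). It also happens under (O2), for the type $(2,2,\gcd(\lambda_3))$, since then only two unknowns are non-central. Under (O1), $f$ is a proper power after a change of coordinate.
\end{proof}

\begin{lemma}\label{group}
Equation \eqref{eq} has a non-abelian solution in each of the following cases.
\begin{enumerate}
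\item The type is $(2,2,m)$, the multiset $\lambda_1\cup\lambda_2$ has an odd part, and one of these holds: $\lambda_3$ has a fractional part; or $m=2$ and both $\lambda_1$ and $\lambda_2$ have odd parts; or $m\geq3$ and $\lambda_1\cup\lambda_2$ has at least three odd parts.
\item The type is polyhedral, there are at least $N$ fractional parts, and, if the type is $(2,3,4)$, the multiset $\lambda_1\cup\lambda_3$ has an odd part.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_a$. Since $A_1A_2A_3=-1$, every choice of the unknowns satisfies \eqref{eq} modulo the derived subgroup $\Gamma'$.

(1) An odd part of $\lambda_1\cup\lambda_2$ has its unknown $X$ outside $\langle A_3\rangle$. The class of $X$ is a full coset of $\Gamma'=\langle A_3^2\rangle$, of size $m$, and its centralizer is $\{\pm1,\pm X\}$. So we may choose all the other unknowns freely and solve for $X$. In the first two subcases every solution is non-abelian. In the third, choose the unknowns of two further odd parts to be different up to sign.

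(2) The group $\Gamma$ has order at most $120$ and at most nine classes. Hence $122$ of the unknowns range over the class $\mathcal C$ of one non-central element $X$. This class generates a normal subgroup containing $Q_8$, so we can give two of these unknowns non-commuting values. The sets $X^{-t}\mathcal C^t=(X^{-1}\mathcal C)^t$ increase with $t$ until they reach $[X,\Gamma]$. Thus the product of the other $120$ ranges over a coset of $[X,\Gamma]$.

The groups $A_4,S_4,S_3,A_5$ have trivial centre. Therefore $[X,\Gamma]=\Gamma'$, and we are done, unless the type is $(2,3,4)$ and $X\in Q_8$. In that case $[X,\Gamma]=Q_8$, and it suffices to solve \eqref{eq} in $\Gamma/Q_8=S_3$. This is possible because the unknown of an odd part of $\lambda_1\cup\lambda_3$ ranges over all transpositions of $S_3$.
\end{proof}

The last hypothesis in (2) is automatic when (O1) fails.

\subsection{Outline of the argument}
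The main task is to solve an unobstructed triple whose surplus is a large multiple of $\sqrt d$. We split off a solvable piece to make the degree equal to $pe$, with $p$ prime and $e<p$. We then group the parts into clusters with sums divisible by $p$. Dividing these sums by $p$ gives a triple of degree $e$, and Proposition \ref{lift} shows that it is enough to solve that triple. We can choose the clusters so that it has one of three simple shapes, each of which can be solved directly. Finally, Hurwitz moves turn the transpositions into the other members of a general datum.

\section{Solvability when few parts are irregular}\label{regular}

The argument in this section is the standard one for bounding the number of apparent singularities of a Fuchsian equation with irreducible monodromy; compare \cite{oh}.

\begin{proposition}\label{rh}
Suppose that, for some type, the triple $\Lambda$ has exactly $n$ parts that are not regular and \eqref{eq} has a non-abelian solution. If $s\geq2n$, then $\Lambda$ is solvable.
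\end{proposition}

\begin{proof}
Let $x_1,\dots,x_n$ be these parts. For $x_j\in\lambda_i$, put $\vartheta_j=x_j/a_i$ and let $X_j=g_jA_i^{x_j}g_j^{-1}$ be the value of its unknown. Let $r$ be the number of regular parts and put $2\nu=r-d=s+2-n$. Then $\prod X_j=(-1)^{2\nu}$.

Choose distinct points $y_1,\dots,y_n\in\mathbb C$. Consider multivalued holomorphic functions $w=(w_1,w_2)$ on their complement, with monodromy $X_j$ around $y_j$. Let $t$ be a local coordinate at $y_j$, and use an eigenbasis of $g_jA_ig_j^{-1}$ whose first vector lies in $g_jv_i$. We require
\[
w=(t^{-\vartheta_j/2}u_1,\ t^{\vartheta_j/2}u_2)\ \text{ at }y_j,\qquad w=z^\nu u\ \text{ at }\infty,
\]
with $u_1,u_2,u$ holomorphic. These conditions define a vector bundle $E$ on $\PP$ of rank $2$ and degree $2\nu$. The Wronskian $w_1\,dw_2-w_2\,dw_1$ of a section of $E$ is a section of $\det E\otimes\Omega^1(\sum y_j)$, which has degree $s$. If $w\neq0$, the Wronskian is non-zero, because the $X_j$ generate an irreducible group.

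Write $E=\mathcal O(\alpha)\oplus\mathcal O(\beta)$ with $\alpha\geq\beta$. The Wronskian of a non-zero section of $E(-\alpha)$ shows that $s-2\alpha\geq0$. Hence $\beta\geq s/2+2-n\geq0$, and $E$ is globally generated. A general section $w$ therefore vanishes nowhere and has $u_1(y_j)\neq0$ for all $j$.

The function $f=\theta\circ[w_1:w_2]$ is single-valued and rational. Let $q$ denote the order of vanishing of the Wronskian at a given point. At $y_j$ the function $f$ takes the value $z_i$ with local degree $x_j+qa_i$. At any other point over $z_i$ its local degree is $(q+1)a_i$, and elsewhere it is $q+1$. Split off $q$ regular parts at each point of the three fibres. We obtain a solvable triple of surplus $\sum q=s$ whose irregular parts are $x_1,\dots,x_n$. A triple of degree $d'$ with these irregular parts has surplus
\[
d'\Big(\frac1{a_1}+\frac1{a_2}+\frac1{a_3}-1\Big)-2-\sum_j(\vartheta_j-1).
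\]
This is strictly increasing in $d'$. So our triple has degree $d$, and it equals $\Lambda$.
\end{proof}

\section{Solvability when the degree has a large prime factor}

Throughout this section $d=pe$, where $p$ is prime and $e<p$.

\begin{proposition}\label{lift}
Let $\Lambda'$ be a solvable triple of degree $e$, and let $\Lambda$ be a triple in which $\lambda_i$ refines $p\cdot\lambda_i'$ for each $i$. If $s=s(\Lambda)\geq2e-2$, then $\Lambda$ is solvable.
\end{proposition}

\begin{proof}
Take variables $c_1,c_2,c_3$ and one variable $y_{i,x}$ for each part, and put
\[
F_i(z)=c_i\prod_{x\in\lambda_i}(z-y_{i,x})^x.
\]
Let $S$ be the scheme over $\mathbb Z$ on which $F_1+F_2+F_3=0$ and on which the $c_i$ and the differences $y_{i,x}-y_{j,x'}$ for $i\neq j$ are invertible. A point of $S$ over a field gives a function $f=-F_1/F_3$ of degree $d$ whose profile over $z_i$ is refined by $\lambda_i$. By Lemma \ref{ops}(1), it suffices to find a complex point of $S$.

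Theorem \ref{groth} gives pairwise coprime polynomials $B_i$ of degree $e$ over $\Fp$, with root multiplicities $\lambda_i'$ and with sum $0$. Taking $F_i=B_i^p$ gives a point of $S$ in characteristic $p$. There are $d+s+5$ variables over $\mathbb Z$ and $d+1$ equations. So the local ring of $S$ at this point has dimension at least $s+5$. We show that
\begin{equation}\label{dim}
\dim S_{\Fp}\leq s+4 .
\end{equation}
It then follows that some component of $S$ dominates $\operatorname{Spec}\mathbb Z$, as required.

The pair $(f,c_3)$ determines a point of $S$ up to finitely many choices. An inseparable $f$ is the $p$-th power of a function of degree $e$. Hence the inseparable locus has dimension at most $(2e+1)+1\leq s+4$.

We stratify the separable locus by the exact profiles $\mu_1,\mu_2,\mu_3$ of $f$. On a stratum, write the factor of $F_i$ belonging to a root $y$ of multiplicity $x$ as $(z^q-b)^{x/q}$, where $q$ is the largest power of $p$ dividing $x$. It suffices to bound the tangent spaces of $\sum F_i=0$ in the variables $c_i$ and $b$.

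A tangent vector induces a variation $\dot f\in H^0(f^*T_{\PP})=H^0(\mathcal O(2d))$. The function $\dot F_i/F_i$ has a pole at $y$ exactly when $\dot b\neq0$. So the only tangent vectors with $\dot f=0$ come from a common rescaling of the $F_i$. Near $y$, in the coordinate $F_i/F_j$ with $j\neq i$, the variation is
\[
\frac{F_i}{F_j}\Big(\frac{\dot F_i}{F_i}-\frac{\dot F_j}{F_j}\Big)\equiv-\frac xq\cdot\frac{F_i}{F_j}\cdot\frac{\dot b}{(z-y)^q}\pmod{(z-y)^x}.
\]
Let $\Delta$ be the divisor with coefficient $x-1$ at each root with $p\nmid x$, and coefficient $x$ at each root with $p\mid x$. Let $w$ be the number of roots of the second kind. The congruence shows that the restriction of $\dot f$ to $\Delta$ lies in a space of dimension at most $w$. Since $f$ is separable, $\Delta$ is bounded by its ramification divisor, so $\deg\Delta\leq2d-2$. The sections vanishing on $\Delta$ thus form a space of dimension $2d+1-\deg\Delta$. Altogether the tangent space has dimension at most
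\[
1+w+2d+1-\deg\Delta=2d+2-\sum v(\mu_i)\leq2d+2-\sum v(\lambda_i)=s+4 .
\]
This proves \eqref{dim}.
\end{proof}

A \emph{cluster} is a non-empty set of parts of a partition whose sum is divisible by $p$. Its \emph{size} is that sum divided by $p$. After disjoint clusters have been chosen, the remaining parts, if any, form a cluster as well. Call a partition of $d$ with $\ell$ parts \emph{rich} if, for some $m\geq1$, all but at most $50p$ of its parts are multiples of $m$, and at least $\ell/50$ of its parts are at most $20m$. If $\ell\geq d/10$, then the partition is rich with $m=1$.

\begin{lemma}\label{bins}
Let $\lambda$ be a rich partition of $d$ with $\ell\geq K_1p$ parts. There is an integer $1\leq a<p$ such that, whenever at most $N+1$ parts are marked, $\lambda$ can be divided into the following clusters:
\begin{enumerate}
\item one for each marked part, consisting of that part and of multiples of $a$;
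\item at least $\ell/p-O(1)$ clusters of size $a$;
\item one further cluster.
\end{enumerate}
In particular $\ell\leq d/a+O(p)$.
\end{lemma}

\begin{proof}
Note that $p$ is large, since $K_1p\leq d<p^2$. Call one of the values $m,2m,\dots,20m$ \emph{abundant} if it occurs at least $2000p$ times. Abundant values exist, and they are smaller than $p$. Let $a$ be their greatest common divisor. Complete each marked part to a cluster with fewer than $p$ copies of an abundant value.

Discard the remaining non-multiples of $m$ and divide all other parts by $m$; put $a_0=a/m\leq20$. Also discard the non-abundant parts up to $20$ and the parts exceeding $p/4000$. Reserve $420p$ copies of each abundant value, and call the other abundant parts \emph{free}. There are at least $\ell/50-O(p)$ free parts. By Lemma \ref{sums}(1), all but at most $20$ of the parts in $(20,p/4000]$ can be grouped into \emph{bundles}, each with sum divisible by $a_0$ and at most $p/200$.

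Now fill bins of capacity $a_0p$, one after another. Add bundles, if any remain, while the empty space exceeds $a_0p/100$. Then add free parts while it exceeds $420$. The space left is a multiple of $a_0$ in $(400,420]$. It is therefore a sum of abundant values, which are at most $20$ and have greatest common divisor $a_0$. Fill it from the reserve, which suffices because there are fewer than $p$ bins. Stop when the free parts run out.

If bundles remain at that time, then each bin has used at most $p/100$ free parts. If none remain, then all but $O(p)$ parts lie in full bins, and each bin has at most $p$ parts. In both cases there are at least $\ell/p-O(1)$ full bins. Each is a cluster of size $a$. Join all unused parts to one of them.
\end{proof}

We fix such an $a$ for each rich partition and call it the \emph{modulus}.

\begin{proposition}\label{divisible}
Let $p\equiv1\pmod{120}$. Every unobstructed triple of degree $d=pe$ with $s\geq K_1p$ is solvable.
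\end{proposition}

\begin{proof}
By Lemma \ref{ops}(3) we may assume that $\ell_i>s$ for all $i$. Fewer than $p$ parts of each $\lambda_i$ are at least $p$. By Proposition \ref{lift}, it suffices to divide the $\lambda_i$ into clusters whose sizes form a solvable triple $\Lambda'$. If each $\lambda_i$ has at least $\ell_i/p-O(1)$ clusters, then
\begin{equation}\label{surplus}
s(\Lambda')\geq s/p-O(1)\geq K_1/2 .
\end{equation}

\medskip
\noindent\textbf{\underline{Case 1}:} \emph{Some partition, say $\lambda_1$, is rich with modulus $1$.} Lemma \ref{bins} gives $\lambda_1'=[x,1^{e-x}]$. For $i=2,3$, set aside a set $Q_i$ of at most $3p$ parts of $\lambda_i$, containing $2p$ parts smaller than $p$, with $\gcd(Q_i)=\gcd(\lambda_i)$. From the other parts extract clusters of at most $p$ parts, by Lemma \ref{sums}(1), until fewer than $p$ parts remain. Let $m$ be the greatest common divisor of the sizes of all these clusters; then $m\leq e<p$.

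If $m>1$, then $m\nmid\gcd(Q_i)$ for some $i$, because (O1) fails. In that case Lemma \ref{sums}(3) gives one more cluster, inside $Q_i$, whose size is not divisible by $m$. Put the remaining parts of each partition into a last cluster.

We apply Theorem \ref{songxu}. Its hypothesis is clear if $m=1$. If $m>1$, then $\gcd(\lambda_2'\cup\lambda_3')\leq m/2$, and \eqref{surplus} gives
\[
x=\ell(\lambda_2')+\ell(\lambda_3')-1-s(\Lambda')\leq 2e/m+2-s(\Lambda')\leq2e/m .
\]
So $\Lambda'$ is solvable.

\medskip
\noindent\textbf{\underline{Case 2}:} \emph{All three partitions are rich, with moduli $2\leq a_1\leq a_2\leq a_3$.} Since $\ell_i\leq d/a_i+O(p)$, we have $\sum1/a_i>1$. So the moduli form a type. We apply Lemma \ref{bins} with some fractional parts marked. The cluster of a marked part $x\in\lambda_i$ has a size $x'$ with $px'\equiv x\pmod{a_i}$. Thus $x'$ is fractional, and it has the parity of $x$ when $a_i$ is even.

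Suppose that the type is $(2,2,m)$. Since (O1) and (O2) fail, and the number of odd parts of $\lambda_1\cup\lambda_2$ is even, $\Lambda$ satisfies the hypothesis of Lemma \ref{group}(1). Mark at most three parts that witness this. Then $\Lambda'$ satisfies it too. If the type is polyhedral and there are at least $N$ fractional parts, we likewise mark at most $N+1$ witnesses for Lemma \ref{group}(2).

Otherwise mark all the fractional parts. Since (O3) fails, $\Lambda$ has a non-abelian solution of \eqref{eq}. Multiply together the unknowns in each cluster, of which at most one is non-central. As $A_i^p=A_i$ and $d\equiv e\pmod 2$, this gives a non-abelian solution for $\Lambda'$.

In every case $\Lambda'$ has at most $N+4$ irregular parts. It is solvable by \eqref{surplus} and Proposition \ref{rh}.

\medskip
\noindent\textbf{\underline{Case 3}:} \emph{Neither of the above holds.} Let $\ell_1\geq\ell_2\geq\ell_3$. Since $\ell_1>d/3$, the partition $\lambda_1$ is rich. Its modulus is at least $2$, so $\ell_1\leq d/2+O(p)$ and $\ell_2>d/4$. Hence $\lambda_2$ is rich and $\lambda_3$ is not. It follows that $\ell_3<d/10$, which forces both moduli to be $2$.

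We first choose the clusters of $\lambda_1$ and $\lambda_2$. If $d$ is odd, mark an odd part in each. If $d$ is even, mark two odd parts in one of them; these exist because (O1) fails. By Lemma \ref{bins}, $\lambda_1'\cup\lambda_2'$ consists of two odd parts $x_1,x_2$, of even parts $x_3\in\lambda_1'$ and $x_4\in\lambda_2'$, and otherwise of twos. Put $u_j=\lfloor(x_j-1)/2\rfloor$. Then
\[
\ell(\lambda_1')+\ell(\lambda_2')=e+1-\sum u_j .
\]

In $\lambda_3$, set aside the $30p$ largest parts. Then set aside $Q_1,\dots,Q_4$ in turn. Each $Q_j$ has at most $3p$ parts, contains $2p$ parts smaller than $p$, and has the same greatest common divisor as the set of all parts not set aside before it. From the rest extract clusters of at most $p$ parts, joining any two that have at most $p/2$ parts. This yields $\kappa\geq\ell_3/p-44$ clusters, each with more than $p/2$ and at most $p$ parts. The count in \eqref{surplus} gives $\sum u_j\leq\kappa-10$. Let $\mu$ be a median of their sizes. Choose disjoint families $U_j$ of $u_j$ clusters, with at least half of each family of size at least $\mu$. We identify $U_j$ with its multiset of sizes, and ignore the indices with $u_j=0$.

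We claim that we can arrange
\begin{equation}\label{good}
\Sigma U_j\geq(2u_j-1)\gcd(U_j).
\end{equation}
Suppose that this fails, and let $m=\gcd(U_j)$. Then $u_j\geq2$, some member of $U_j$ has size $m$, and $\mu<4m$. A cluster of size less than $4m$ has fewer than $p/5$ parts exceeding $20m$. So $\lambda_3$ has at least $(\kappa/2)(3p/10)\geq\ell_3/50$ parts that are at most $20m$. As $\lambda_3$ is not rich, $m$ does not divide $\gcd(Q_j)$. Lemma \ref{sums}(3) gives a cluster in $Q_j$ of size not divisible by $m$. Exchange it for a member of $U_j$, keeping one of size $m$. The new greatest common divisor $m'$ is at most $m/2$, and the new sum is at least $(u_j-1)m+m'\geq(2u_j-1)m'$. This proves the claim.

Split $U_j$ into $U_j^+$ and $U_j^-$ so that $w_j=\Sigma U_j^+-\Sigma U_j^-$ satisfies $0<w_j\leq2\max U_j$. By \eqref{good}, $\Sigma U_j^+\geq u_j\gcd(U_j)$. Theorem \ref{songxu}, with surplus $0$, gives a function $h$ with zeros of orders $U_j^+$, poles of orders $U_j^-\cup\{w_j\}$, profile $[u_j,1,\dots,1]$ over $1$, and no other ramification. The preimage of $[-1,1]$ under $(h+h^{-1})/2$ is a connected bicoloured plane graph $M_j$. It has a distinguished vertex of degree $2u_j$, and its other vertices have degree $2$. Its faces have degrees $U_j\cup\{w_j\}$, where the degree of a face is half its perimeter. Every face touches the distinguished vertex, since a face bounded only by vertices of degree $2$ is bounded by the whole graph.

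Put all parts of $\lambda_3$ outside the $U_j$ into one cluster, of size $y$. It contains the $30p$ largest parts, so $y\geq30$ and $y\geq10\max U_j$. Hence $t=y-\sum w_j\geq y/5\geq6$. Also $t\equiv e\equiv d\pmod2$. Take a bicoloured path with $t$ edges. By parity, we can assign its two ends to $x_1,x_2$ and two inner vertices to $x_3,x_4$, with the colours matching $\lambda_1'$ and $\lambda_2'$.

Attach $M_j$, suitably coloured, by its distinguished vertex to the vertex assigned to $x_j$, so that the path lies in the face of degree $w_j$. The resulting plane graph has $e$ edges and vertex degrees $\lambda_1'$ and $\lambda_2'$. Its face degrees are $\{y\}\cup\bigcup U_j=\lambda_3'$. The corresponding Belyi function shows that $\Lambda'$ is solvable.
\end{proof}

\section{Solvability in arbitrary degree}\label{alldegrees}

\begin{proposition}\label{triples}
Every unobstructed triple of degree $d$ with $s\geq K_2\sqrt d$ is solvable.
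\end{proposition}

\begin{proof}
Since $s<2d$, the degree is large. By the prime number theorem for progressions, there is a prime $p\equiv1\pmod{120}$ with $\sqrt d<p<2\sqrt d$. We may assume that $p\nmid d$ and that $\ell_i>s$ for all $i$. We construct an unobstructed triple $\Lambda^*$, of smaller degree divisible by $p$ and of surplus $s-O(p)$, whose solvability implies that of $\Lambda$. Proposition \ref{divisible} then finishes the proof.

\medskip
\noindent\textbf{\underline{Case 1}:} \emph{All $\ell_i\geq d/10$.} Let $b_i$ be the least value occurring at least $2000p$ times in $\lambda_i$. Then $b_i\leq20$ and $\ell_i\leq d/b_i+O(p)$, so $\sum1/b_i>1$. Hence there is a solvable triple of degree $q\leq400$ whose $i$-th partition has all parts equal to $b_i$. Indeed, this is trivial if some $b_i=1$, and otherwise we use $\theta$. Delete $t<p$ copies of it from $\Lambda$, where $tq\equiv d\pmod p$. Lemma \ref{ops}(2) recovers $\Lambda$ from the resulting triple $\Lambda^*$.

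Each $b_i$ still occurs at least $N$ times, so (O1) and (O2) still fail. Consider any numbering and any polyhedral type. If a deleted part is fractional, then Lemma \ref{group}(2) applies to $\Lambda^*$. If none is, then the deleted unknowns are central, and their product is $(-1)^{tq}$ by Lemma \ref{necessary}. So (O3) still fails.

\medskip
\noindent\textbf{\underline{Case 2}:} \emph{Some partition, say $\lambda_1$, has at least $d/100$ ones.} Set aside cores of $\lambda_2$ and $\lambda_3$. The $2p$ smallest of the other parts of $\lambda_2\cup\lambda_3$ are at most $2d/s<p$. We may assume that $p$ of them lie in $\lambda_2$. By Lemma \ref{sums}(2), a set $W$ of fewer than $p$ of these has sum $w\equiv d\pmod p$. We have $w\leq4d/K_2$.

Merge $p$ parts of $\lambda_3$, outside the core and outside those $2p$ parts, into a single part $y$. Then $y>w$. Form $\Lambda^*$ by deleting $w$ ones from $\lambda_1$, deleting $W$ from $\lambda_2$, and replacing $y$ by $y-w$. The triple $([1^w],W,[w])$ is solvable, so Lemma \ref{ops} recovers $\Lambda$. Condition (O1) still fails because the cores and some ones survive. Conditions (O2) and (O3) fail because at least $N$ ones survive, by Lemma \ref{group}(2).

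\medskip
\noindent\textbf{\underline{Case 3}:} \emph{Neither of the above holds.} Say $\ell_3<d/10$. Each $\ell_i$ is at most $0.505d$, so $\ell_1,\ell_2\geq0.39d$. Hence $\lambda_1$ and $\lambda_2$ each have at least $d/10$ twos. Set aside a core of $\lambda_3$. Among the $p-1$ smallest of its other parts choose a set $W$ with sum $w$ such that $2w\equiv d\pmod p$. As before, $w\leq4d/K_2$. Merge $p$ further parts outside the core into a part $y>w$.

Form $\Lambda^*$ by deleting $w$ twos from each of $\lambda_1$ and $\lambda_2$, deleting $W$, and replacing $y$ by $y-w$. The triple $([2^w],[2^w],[w,w])$ is solvable, so Lemma \ref{ops} recovers $\Lambda$. For each $m$, the parts of $\lambda_3$ not divisible by $m$ are either unchanged or number at least $N$ both before and after. So (O1) and (O2) still fail. For any polyhedral type, the twos of $\lambda_1$ or those of $\lambda_2$ are fractional, so (O3) fails by Lemma \ref{group}(2).
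\end{proof}

\section{Completing the proofs of the main theorems}\label{final}

The next lemma builds longer cycles out of transpositions. Here a \emph{cycle} is a permutation with exactly one non-trivial orbit.

\begin{lemma}\label{absorb}
Suppose that a realizable datum has, as distinct members, a class of transpositions and a class of $n$-cycles. If at least $2n$ of its members are classes of cycles, then it remains realizable when those two members are replaced by the class of $(n+1)$-cycles.
\end{lemma}

\begin{proof}
Take a realizing tuple, with transposition $t$ and $n$-cycle $\tau$, and write $t^w=w^{-1}tw$. We move $t$ past its neighbours by the Hurwitz moves
\[
(t,\sigma)\longleftrightarrow(t\sigma t,t),\qquad(t,\sigma)\longleftrightarrow(\sigma,t^\sigma),
\]
and call the first one a \emph{slide}. Suppose that at some stage the supports of $t$ and $\tau$ share exactly one point. Then we slide $t$ next to $\tau$ and multiply the two entries. The product is an $(n+1)$-cycle and transitivity is preserved, so we are done.

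Suppose that this never happens. Then the support $\Omega$ of $\tau$ never changes, and $t$ always preserves it. We claim that in every tuple reached, $t^w$ preserves $\Omega$ for every word $w$ in the other entries and their inverses. We use induction on the length of $w$.

A slide inserts copies of $t$ into $w$. A copy at the beginning does not affect $t^w$. The other copies multiply $w$ on the right by elements $t^u$, with $u$ a proper terminal segment of $w$, and these preserve $\Omega$ by induction. So the truth of the claim for $w$ is unaffected by slides. We may thus assume that $t$ is adjacent, on the appropriate side, to the entry giving the first letter of $w$. A move of the second kind then conjugates $t$ by this letter and leaves the other entries unchanged. This shortens $w$ and proves the claim.

It follows that the normal closure of $t$ preserves $\Omega$. Its orbits are blocks of some size $b$ with $2\leq b\leq n$. The corresponding rational function therefore factors as $f=g\circ h$ with $\deg h=b$. An entry that is a cycle corresponds to a fibre of $f$ with a single critical point $y$. This point is critical for $h$, since otherwise $h^{-1}(h(y))$ would contain at least two critical points of $f$. Hence at most $2b-2<2n$ entries are cycles, a contradiction.
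\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Let $D$ be unobstructed, with $k\geq K\sqrt d$ members. Since $k\leq2d-2$, the degree is large.

\medskip
\noindent\textbf{\underline{Step 1}:} The $\lfloor k/2\rfloor$ members of smallest index have index at most $4d/k$. Sort them according to the interval $[2^j,2^{j+1})$ containing their index, and form groups of three within each interval. We get $r_0\geq k/6-O(\log d)\geq k/7$ groups. In a group of total index $V$, each class moves at most $V$ points. By Corollary \ref{forest} in degree $V+1$, we may replace the group by the class of $(V+1)$-cycles. Call these the \emph{short cycles}. Their lengths are at most $12d/k+1\leq r_0/2$. Let $r\geq r_0$ be their total index.

\medskip
\noindent\textbf{\underline{Step 2}:} We merge the other members until three remain, keeping their list unobstructed. Suppose that at least four remain. Let $\beta$ have the smallest index and $\alpha$ the next smallest. Then
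\begin{equation}\label{small}
3v(\alpha)+v(\beta)\leq2d-r,\qquad v(\alpha)+v(\beta)\leq d-r/2 .
\end{equation}
Choose a core $R$ of $\alpha$ with $O(\log d)$ parts, taking $R=[1^N]$ if $\alpha$ has at least $N$ ones. Put $w=\Sigma R$.

The partition $\beta$ has at least $d-2v(\beta)$ ones, and we claim that this is at least $w$. If $R=[1^N]$, this holds because $d-2v(\beta)\geq r/2$. Otherwise $v(\alpha)\geq(d+w)/2-O(\log d)$, and \eqref{small} gives $d-2v(\beta)\geq3w+2r-O(\log d)\geq w$.

Remove $R$ from $\alpha$ and $w$ ones from $\beta$. By \eqref{small}, the resulting partitions of $d-w$ have total index at most $d-w-r/2+O(\log d)<d-w$. Apply Corollary \ref{forest} to them and restore $R$. This lets us replace $\alpha$ and $\beta$ by a partition $\gamma$ obtained from $\alpha$ by merging parts outside $R$.

For every $m$, either $\alpha$ and $\gamma$ both have at least $N$ parts not divisible by $m$, or only multiples of $m$ have been merged. So (O1) and (O2) do not arise. Neither does (O3): in the first situation Lemma \ref{group}(2) applies, and in the second we have only multiplied central unknowns together.

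\medskip
\noindent\textbf{\underline{Step 3}:} We are left with the short cycles and an unobstructed triple of surplus $r\geq K\sqrt d/7$. By Proposition \ref{triples}, this triple together with $r$ transpositions is realizable. Allot to each short cycle as many transpositions as its index, and assemble it from them by Lemma \ref{absorb}. The lemma applies at each step, since there are always at least $r_0$ cycles and the one being lengthened has length at most $r_0/2$. Undoing the replacements of Steps 1 and 2 gives a realization of $D$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
A quotient of $D$ has degree at most $d/2$ and at least $K\sqrt d-3\geq K\sqrt{d/2}$ members. So the hypothesis on the number of members passes to quotients. Given a sequence as in the statement, $D_t$ is realizable by Theorem \ref{A}. Since branch points can be prescribed, composing with Klein maps realizes $D_{t-1},\dots,D_0$ in turn.

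Conversely, let $f$ realize $D$. If $D$ is unobstructed, take $t=0$. Otherwise $f=\phi\circ h$ by Lemma \ref{necessary}. The datum of $h$ is a realizable quotient of $D$, and we conclude by induction on the degree.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C}}]
Suppose that every member has greatest common divisor $1$. Then (O1) and (O2) fail. For any three members and any polyhedral type, each $\lambda_i$ has a fractional part. Since $A_1$ is conjugate to $-A_1$, it suffices to solve \eqref{eq} in $G$.

A fractional part of $\lambda_1$ and one of $\lambda_2$ give classes of elements of orders $2$ and $3$. Such elements never commute in $G$. In $A_4$ and $S_4$ the product of these two classes is a full coset of the derived subgroup, so there is a solution. In $A_5$ it consists of all non-identity elements, and the fractional part of $\lambda_3$ lets us make the product of the other unknowns non-trivial. So (O3) fails, and Theorem \ref{A} applies.

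Finally, let $q\leq\sqrt d/K$ be the least prime factor of $d$, and let $k>1+d/q$. If some member has greatest common divisor larger than $1$, then it has at most $d/q$ parts. Wei's theorem \cite[Theorem 1.2]{we}, that a datum with $k>1+\min\ell(\lambda_i)$ is realizable, then applies. Otherwise we use the first assertion.
\end{proof}

\end{document}
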